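\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CP}[1]{\mathbb{C}P^{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lift}[1]{\langle #1\rangle}

\title{Knotted symplectic balls and non-unique blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the symplectic embeddings of a ball in a closed connected
symplectic manifold need not be isotopic. In each even dimension at least
six we give a rational projective manifold in which a ball of fixed size
has infinitely many isotopy classes of embeddings. In each even dimension
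at least ten we give a simply connected projective manifold with
infinitely many pairwise non-symplectomorphic one-point blow-ups of the
same size. The examples are obtained from the regular levels of a
semi-free Hamiltonian circle action.
\end{abstract}

\maketitle

\section{Introduction.}\label{s:intro}

Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n$,
and let $B(a)=\{z\in\CC^n:\pi|z|^2\le a\}$ be the ball of size $a$. Two
symplectic embeddings $B(a)\to M$ are \textbf{isotopic} if a smooth path
of symplectic embeddings joins them. An embedding defines a
\textbf{blow-up of size $a$}: one removes the interior of the ball and
collapses the Hopf circles of its boundary. The diffeomorphism type of the
blow-up, the cohomology class of its symplectic form and the deformation
class of this form do not depend on the embedding \cite[\S7.1]{MS1}. Two
basic questions remain.
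\begin{enumerate}
\item Are any two symplectic embeddings $B(a)\to M$ isotopic?
\item Are any two blow-ups of $M$ of size $a$ symplectomorphic?
\end{enumerate}
They go back to the work of McDuff \cite{Mc91,Mc93}; see
\cite[Chapter 14]{MS1} and \cite{Sch} for the surrounding problems. In
this paper we answer both in the negative. Our first result is the
following.

\begin{theorem}\label{t:balls}
Let $n\ge3$, let $Z\subset\CP{n-1}$ be a smooth plane cubic, and let $M$
be the complex blow-up of $\CP{n-1}\times\CP1$ along $Z\times\{0\}$. There
are a K\"ahler form on $M$ and an $\eps>0$ such that, for every
$a\in(1-\eps,1)$, the ball $B(a)$ has infinitely many pairwise
non-isotopic symplectic embeddings in $M$.
\end{theorem}

Non-isotopic balls may still be related by a symplectomorphism, and then
their blow-ups agree. In higher dimensions we can exclude this as well.

\begin{theorem}\label{t:blowups}
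For every $n\ge5$ there are a simply connected projective K\"ahler
manifold $M'$ of real dimension $2n$, a number $a>0$ and a sequence of
symplectic embeddings $B(a)\to M'$ whose blow-ups $W_0,W_1,W_2,\dots$ are
pairwise non-symplectomorphic.
\end{theorem}

The earlier results for closed manifolds that we know of point the other
way. The answer to both questions is positive for $\CP2$ \cite{Mc91} and,
after work of Lalonde \cite{La} and Biran \cite{Bi}, for all rational and
ruled four-manifolds \cite{Mc98}. In higher dimensions Entov and Verbitsky
\cite{EV} proved connectedness and transitivity theorems for embeddings of
K\"ahler type. Guillemin and Sternberg \cite{GS} showed that the germ at
$a=0$ of the family of blow-up forms is independent of choices. The
classical example of non-isotopic balls is the camel space \cite{EG,MT}.
It is not closed, since the wall separating the two balls is a hypersurface
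deleted from $\RR^{2n}$.

Our construction has some resemblance to the point of view of Gonz\'alez \cite{Go}. He
describes a semi-free Hamiltonian $S^1$-manifold by its regular slices,
which are circle bundles over reduced spaces, and by its germs at the
critical levels. Isomorphisms are then built upwards from the minimum. That
the choices made along the way can matter was shown by Kessler and
Wardenski \cite{KW}. Here we consider the rotation of the second factor of
$\CP{n-1}\times\CP1$. A submanifold $Z$ of the reduced space $\CP{n-1}$
can be lifted to a regular level in many ways, indexed by $H^1(Z;\ZZ)$.
Starting from the minimum, where the orbits collapse, we carry one fixed
neighborhood of $Z\times\{0\}$ to a neighborhood of any of these lifts.
Blowing up a lift therefore always gives the same manifold $M$. On the
other hand, there is room for a large ball below the regular level and for
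another above it, and such balls remember which lift was used.

Informally, the lift plays the role of the camel's wall. The lines through
the centre of a ball sweep out a copy of $\CP{n-1}$. If the ball is almost
as large as a line, none of these lines has enough area left to meet the
blown-up submanifold, and so this copy of $\CP{n-1}$ can never cross it.
To turn this into a proof we use the bordism class of a compact moduli
space of spheres of least area. The idea of distinguishing cohomologous,
deformation equivalent forms in this way is due to McDuff \cite{Mc87}.
Related refinements of Gromov--Witten invariants were recently studied by
Smith and Ward \cite{SW}. Our invariant is the homology class of a lift of
the swept hypersurface to a circle bundle.

The proofs are given in stages. In \S\ref{s:general} we describe the balls
and hypersurfaces to be used. In \S\ref{s:twist} we construct the examples
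and compute their invariants, and in \S\ref{s:large} we prove symplectic
invariance and deduce the theorems. Our method does not decide question
(2) in dimensions six and eight, and it says nothing about dimension four
or about $M=\CP n$.

\section{General Setting.}\label{s:general}

Throughout $n\ge3$, and (co)homology has integer coefficients unless we
say otherwise. Let $X=\CP{n-1}$ with the Fubini--Study form for which a
line has area $1$. Fix a coordinate hyperplane $\Pi\subset X$, and identify
$X\setminus\Pi$ symplectically with the open ball of size $1$ in
$\CC^{n-1}$ in the usual toric way. Let $D=\{w\in\CC:\pi|w|^2<1\}$. Then
\[
B(a)\subset (X\setminus\Pi)\times D\qquad\text{for all } a<1 .
\]

\begin{definition}
A \textbf{chart} in a symplectic $2n$-manifold $(M,\om)$ is a symplectic
embedding $\chi:X\times D\to M$. Its \textbf{core} is
$Q=\chi(X\times\{0\})$, and its \textbf{ball of size $a$} is
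$\chi|_{B(a)}$.
\end{definition}

Let $M$ be closed and let $(W,\Omega)$ be its blow-up along such a ball. We
write $x\in H^2(W)$ for the class dual to the exceptional divisor and
$\ell$ for the class of a line in this divisor, so that $x(\ell)=-1$. For
any $a'\in(a,1)$ there is a continuous \textbf{blow-down map} $b:W\to M$
which is the identity outside $\chi(B(a'))$, is radial on the shell between
the two balls, and sends the exceptional divisor to the centre. We have
\begin{equation}\label{eq:classes}
[\Omega]=b^*[\om]-ax,\qquad c_1(W)=b^*c_1(M)-(n-1)x,\qquad x\cup b^*y=0
\end{equation}
for every class $y$ of positive degree. Let $L\in H_2(W)$ be the class of
a line in $\chi(\Pi\times\{0\})$.

\begin{definition}\label{d:ruled}
Let $(W,\Omega)$ be any closed symplectic $2n$-manifold and let
$A\in H_2(W)$. A symplectic submanifold $\Sigma\subset W$ of codimension
two is \textbf{$A$-ruled} if $\Sigma\cdot A=-1$, the map
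$H_2(\Sigma)\to H_2(W)$ is injective, and there is an $\Omega$-tame almost
complex structure $J$ with the following properties.
\begin{itemize}
\item $J$ is integrable near $\Sigma$, and $\Sigma$ is a complex
hypersurface biholomorphic to the one-point blow-up of $\CP{n-1}$.
\item The fibres of the ruling $\Sigma\to\CP{n-2}$ represent $A$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l:ruled}
Let $W$ be the blow-up of $M$ along the ball of size $a$ of a chart, and
let $\Sigma\subset W$ be the proper transform of the core $Q$. Then
$\Sigma$ is $A$-ruled for $A=L-\ell$. Moreover $\Omega(A)=1-a$, $x(A)=1$,
and $b$ maps $\Sigma$ onto $Q$ with degree one.
\end{lemma}

\begin{proof}
View $D$ as a disc about a pole of a sphere of large area $\lambda$. The
blow-up of $X\times S^2$ along $B(a)$ is the toric manifold with moment
polytope
\begin{equation}\label{eq:polytope}
\{y\in\RR^n_{\ge0}:\ y_1+\dots+y_{n-1}\le1,\ \ y_n\le\lambda,\ \
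y_1+\dots+y_n\ge a\},
\end{equation}
and $\Sigma$ lies over the facet $y_n=0$. By Delzant's theorem \cite{De}
this manifold has a compatible complex structure for which it is the
complex blow-up of $X\times\CP1$ at a point and $\Sigma$ is the proper
transform of $X\times\{0\}$. The fibres of the ruling are the proper
transforms of the lines through that point. Their class is $L-\ell$, and
$\Sigma\cdot(L-\ell)=0-1$. Transport this complex structure to a
neighborhood of $\Sigma$ in $W$ and extend it to a tame $J$. The group
$H_2(\Sigma)$ is generated by $L$ and $\ell$, on which $(\Omega,x)$ takes
the independent values $(1,0)$ and $(a,-1)$. This gives the injectivity and
the values on $A$. The last claim holds because $b$ is radial.
\end{proof}

Finally, let $P\to W$ be a principal circle bundle with Euler class $e$,
and let $\Sigma\subset W$ be a closed, oriented, simply connected
submanifold with $e|_\Sigma=0$. Then $P|_\Sigma$ has a section, which is
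unique up to homotopy because $H^1(\Sigma)=0$. We call the image of the
fundamental class under this section the \textbf{lifted class}, and write
it as
\[
\lift\Sigma\in H_{\dim\Sigma}(P).
\]
By homotopy lifting it does not change under isotopies of $\Sigma$.

\section{Twisting Along a Regular Level.}\label{s:twist}

\subsection{Basic data.}\label{ss:data}
Let $S=\CP1$ be the round sphere of area $52$. We identify
$S\setminus\{\infty\}$ with $\{w\in\CC:\pi|w|^2<52\}$ by a rotation
equivariant symplectomorphism. (We only need an integer larger than
$16\pi+1$.) Let $V=X\times S$ with the product K\"ahler form $\om_V$, and
let $h,F\in H^2(V)$ be the positive generators coming from $X$ and $S$.
Thus $[\om_V]=h+52F$. The function $H=\pi|w|^2$ generates a semi-free
circle action on $V$, all of whose reduced spaces are $X$. Cohomology
classes keep their names when they are pulled back.

Let $Z\subset X$ be a connected complex submanifold of complex dimension
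$d$, and put $c=n-d$. We assume
\begin{equation}\label{eq:assume}
b_1(Z)>0,\qquad c\ge d+1 .
\end{equation}
We will use two cases.
\begin{itemize}
\item[(I)] $n\ge3$, $d=1$, and $Z$ is a plane cubic.
\item[(II)] $n\ge5$, $d=2$, and $Z$ is an abelian surface in
$\CP4\subset X$. Such surfaces exist by \cite{HM}.
\end{itemize}
Fix a smooth map $\theta:Z\to\RR/\ZZ$ whose class $[\theta]\in H^1(Z)$ is
not zero.

By the symplectic neighborhood theorem, a neighborhood of $Z$ in $X$ is a
disc bundle $\{R<3\delta\}$ in the Hermitian normal bundle of $Z$, where
$R=\pi|v|^2$ is the Hamiltonian of the rotation of the fibres. Extend
$\theta$ by the bundle projection. It is rotation invariant, so
\begin{equation}\label{eq:commute}
\{R,\theta\}=0 .
\end{equation}
Set $U=\{R\le\delta\}\times\{|w|\le1\}$. This is a compact neighborhood of
$Z\times\{0\}$ in $V$.

Let $p:M\to V$ be the complex blow-up along $Z\times\{0\}$, which has
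complex codimension $c$. Let $E$ be the exceptional divisor and
$e\in H^2(M)$ its dual class. The manifold $M$ is simply connected, and
$h,F,e$ is a basis of $H^2(M)$. The class $-e$ is represented by a closed
$(1,1)$-form $\eta$ supported in the interior of $p^{-1}(U)$ and positive
on the fibres of $E\to Z$, and
\[
\om=p^*\om_V+\eps\eta
\]
is K\"ahler for all small $\eps>0$ \cite[\S3.3.3]{Vo}. We fix such an
$\eps$ with
\begin{equation}\label{eq:eps}
1/\eps\in\ZZ,\qquad \eps<1/n .
\end{equation}
Then $[\om]=h+52F-\eps e$, and $(V\setminus U,\om_V)$ is an open subset of
$(M,\om)$. We put
\[
Y=M\setminus E=V\setminus(Z\times\{0\}).
\]

\subsection{From the minimum to a regular level.}
For each integer $k\ge0$ let $u_k=\exp(2\pi ik\theta)$. The graph of $2u_k$
over $Z$ is a lift of $Z$ to the regular level $H=4\pi$. We move
$Z\times\{0\}$ to this graph by a flow resembling the lifting step in
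symplectic folding \cite{LM}. It is essential that the neighborhood $U$
does not shrink as $k$ grows.

\begin{lemma}\label{l:twist}
For each $k\ge0$ there is a Hamiltonian diffeomorphism $\Psi_k$ of $V$,
supported in $X\times\{|w|\le4\}$, such that
\begin{enumerate}
\item $\Psi_k(U)$ is disjoint from $X\times D$;
\item the $S$-coordinate of $\Psi_k(z,0)$ is $2u_k(z)$ for all $z\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\in\CC$ let $T_u:\CC\to\RR$ be the linear function whose Hamiltonian
flow is $w\mapsto w+tu$. Choose cut-off functions $f,g$ with $f=1$ on
$[0,\delta]$, $f=0$ on $[2\delta,\infty)$, $g=1$ on $[0,3]$ and $g=0$ on
$[4,\infty)$. Define
\[
G_k(q,w)=f(R(q))\,g(|w|)\,T_{u_k(q)}(w),\qquad q\in\{R<3\delta\},
\]
and extend it by zero to $V$. This function depends on $q$ only through
$R$ and $\theta$. By \eqref{eq:commute} both $R$ and $\theta$, and hence
$u_k$, are constant along its flow. Where $R\le\delta$ and $|w|\le3$ the
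flow satisfies $\dot w=u_k$. So the trajectory of $(q,w)\in U$ has
$S$-coordinate $w+tu_k(q)$ for $0\le t\le2$. Let $\Psi_k$ be the time $2$
map. Then (2) is clear, and (1) holds because $|w+2u_k(q)|\ge1$ while $D$
has radius less than $1$.
\end{proof}

By (1) we obtain charts
\[
\chi_k=\Psi_k^{-1}|_{X\times D}:X\times D\to V\setminus U\subset M,
\qquad k\ge0 .
\]
Identifying $D$ with the round open disc of area $1$ about $\infty\in S$,
compatibly with rotations, we get one more chart $\chi_\infty$. Its image
is disjoint from the image of every $\chi_k$, since $16\pi<51$. Denote the
cores by $Q_k$ and $Q_\infty$. They lie in $Y$. Since $\Psi_k$ is isotopic
to the identity of $V$, a line in any of these cores has pairings
\begin{equation}\label{eq:line}
(h,F,e)=(1,0,0).
\end{equation}

\begin{lemma}\label{l:link}
There is a class $\zeta\in H_{2c}(Y)$ of infinite order such that
\[
h^{d-1}\cap\big([Q_k]-[Q_\infty]\big)=k\zeta\qquad\text{for all }k\ge0 .
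\]
\end{lemma}

\begin{proof}
Consider the Thom isomorphism followed by the boundary map,
\[
\tau:H_i(Z)\cong H_{i+2c}(V,Y)\to H_{i+2c-1}(Y).
\]
It commutes with the cap product with $h$. It is injective for $i=1$,
because $H_{2c+1}(V)=0$.

Let $v\in S^1$ be a regular value of $u_k|_Z$, and let $\gamma\subset S$ be
the meridian from $0$ to $\infty$ in the direction $v$. The submanifold
$\Psi_k^{-1}(X\times\gamma)\subset V$ is a bordism between $Q_k$ and
$Q_\infty$. By Lemma \ref{l:twist}(2) it meets $Z\times\{0\}$ transversally
in $(u_k|_Z)^{-1}(v)$, which is Poincar\'e dual in $Z$ to $k[\theta]$.
Hence
\[
[Q_k]-[Q_\infty]=\pm k\,\tau(\mathrm{PD}[\theta])\quad\text{in }H_{2n-2}(Y),
\]
where the sign depends only on orientation conventions. Take
$\zeta=\pm\tau(\mathrm{PD}(h^{d-1}\cup[\theta]))$. By the hard Lefschetz
theorem for $Z$, the class $\mathrm{PD}(h^{d-1}\cup[\theta])\in H_1(Z)$ has
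infinite order. So does $\zeta$.
\end{proof}

\subsection{The circle bundle of the exceptional divisor.}
An isotopy of balls in $M$ is free to cross $E$. We therefore replace $Y$
by a space that lies over all of $M$. Let $P\to M$ be the unit circle
bundle of $\mathcal O(E)$. Its Euler class is $e$, and the tautological
section of $\mathcal O(E)$ gives a section $s:Y\to P$.

\begin{lemma}\label{l:inj}
The map $s_*:H_{2c}(Y)\to H_{2c}(P)$ is injective.
\end{lemma}

\begin{proof}
Let $N\to Z$ be the unit sphere bundle of the normal bundle of
$Z\times\{0\}$ in $V$. Its fibre is $S^{2c-1}$. Let $\mu:N\times S^1\to N$
be scalar multiplication. A closed tubular neighborhood of $E$ is the
quotient of $N\times D^2$ by $(v,z)\sim(tv,t^{-1}z)$, $t\in S^1$, and the
restriction of $P$ to it is $N\times D^2$. The closure $Y_0$ of its
complement is a deformation retract of $Y$. Let $i:N\to Y_0$ be the
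inclusion of the boundary. Trivializing $P$ over $Y_0$ by $s$ we get
\[
P=(Y_0\times S^1)\cup(N\times D^2),
\]
where $(v,t)\in N\times S^1\subset Y_0\times S^1$ is glued to
$(tv,t^{-1})$.

Suppose that $\xi\in H_{2c}(Y_0)$ and $s_*\xi=0$. By the Mayer--Vietoris
sequence there are $\alpha\in H_{2c}(N)$ and $\alpha'\in H_{2c-1}(N)$ such
that $\alpha\times[\mathrm{pt}]+\alpha'\times[S^1]$ maps to
$\xi\times[\mathrm{pt}]$ in $Y_0\times S^1$ and to zero in $N\times D^2$.
In particular
\[
i_*\alpha=\xi,\qquad \alpha+\mu_*(\alpha'\times[S^1])=0 .
\]
By \eqref{eq:assume} we have $H_{2c-1}(Z)=0$, so the Gysin sequence shows
that $\alpha'$ is a multiple of the class of a fibre $S^{2c-1}$. The circle
action preserves this fibre, and $H_{2c}(S^{2c-1})=0$. Therefore
$\mu_*(\alpha'\times[S^1])=0$, whence $\alpha=0$ and $\xi=0$.
\end{proof}

Since $\lift{Q_k}=s_*[Q_k]$, the last two lemmas give the main result of
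this section.

\begin{proposition}\label{p:compute}
The class $\hat\zeta=s_*\zeta\in H_{2c}(P)$ has infinite order, and
\[
h^{d-1}\cap\big(\lift{Q_k}-\lift{Q_\infty}\big)=k\hat\zeta
\qquad\text{for all }k\ge0 .
\]
\end{proposition}

\section{Large Balls.}\label{s:large}

\subsection{Some results on holomorphic spheres.}
Let $(W,\Omega)$ be a closed symplectic $2n$-manifold. For a tame $J$, let
$\mathcal M^*(A,J)$ be the space of simple $J$-holomorphic maps $S^2\to W$
in the class $A$, and let $G=\mathrm{PSL}_2(\CC)$. We need the following
facts from \cite[Chapters 3 and 5]{MS2}.
\begin{itemize}
\item[(a)] If $J$ is integrable near the image of $u$ and
$H^1(S^2,u^*TW)=0$ (sheaf cohomology), then $u$ is regular, and near $u$
the moduli space carries its complex orientation.
\item[(b)] If all elements of $\mathcal M^*(A,J_0)$ and
$\mathcal M^*(A,J_1)$ are regular, then for a generic path $J_t$ of tame
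structures from $J_0$ to $J_1$ the space
$\{(t,u):u\in\mathcal M^*(A,J_t)\}$ is an oriented bordism between these
two manifolds.
\item[(c)] Suppose that $\Omega(H_2(W))\subset\eps\ZZ$ and
$\Omega(A)=\eps$. Then every sphere in the class $A$ is simple and no
bubbling can occur. By Gromov compactness, the quotient of the bordism in
(b) by the free and proper action of $G$ is a compact manifold.
\end{itemize}

\begin{proposition}\label{p:invariance}
Suppose that $\Omega(H_2(W))\subset\eps\ZZ$ and $\Omega(A)=\eps$. Let
$e,x\in H^2(W)$ satisfy
\[
e(A)=0,\qquad x(A)=1,\qquad e\cup x=0,
\]
and let $P_W\to W$ be the circle bundle with Euler class $e$. If
$\Sigma_0$ and $\Sigma_1$ are $A$-ruled, then $e$ vanishes on both, and
$\lift{\Sigma_0}=\lift{\Sigma_1}$ in $H_{2n-2}(P_W)$.
\end{proposition}

\begin{proof}
Let $J_i$ be the structure given by Definition \ref{d:ruled} for
$\Sigma_i$. A $J_i$-holomorphic sphere that is not contained in the complex
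hypersurface $\Sigma_i$ meets it non-negatively. As $\Sigma_i\cdot A=-1$,
every $J_i$-sphere $u$ in the class $A$ lies in $\Sigma_i$. By the
injectivity of $H_2(\Sigma_i)\to H_2(W)$ it represents the fibre class of
$\Sigma_i$. Its projection to $\CP{n-2}$ then has degree zero, so $u$
parametrizes a fibre. The bundle $u^*TW$ has a holomorphic filtration with
quotients $\mathcal O(2)$, $\mathcal O^{\oplus(n-2)}$ and $\mathcal O(-1)$.
Hence $u$ is regular by (a).

Let $\mathcal W$ be the bordism in (b), and put
\[
\mathcal B=\mathcal W/G,\qquad \mathcal C=\mathcal W\times_GS^2 .
\]
By (c), $\pi:\mathcal C\to\mathcal B$ is an oriented $S^2$-bundle over a
compact oriented manifold. The evaluation map
$\mathrm{ev}:\mathcal C\to W$ identifies $\partial\mathcal C$ with
$\Sigma_1\sqcup(-\Sigma_0)$.

We claim that $\mathrm{ev}^*e=0$. The class $\mathrm{ev}^*x$ restricts to a
generator on each fibre of $\pi$. By the Leray--Hirsch theorem,
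$H^*(\mathcal C)$ is a free $H^*(\mathcal B)$-module with basis
$1,\mathrm{ev}^*x$. Since $e(A)=0$, we have $\mathrm{ev}^*e=\pi^*\bar e$
for some $\bar e\in H^2(\mathcal B)$. Then
\[
0=\mathrm{ev}^*(e\cup x)=\pi^*\bar e\cup\mathrm{ev}^*x ,
\]
which forces $\bar e=0$. This proves the claim.

It follows that $\mathrm{ev}$ lifts to a map $\mathcal C\to P_W$. On the
boundary this lift consists of sections over $\Sigma_0$ and $\Sigma_1$.
Thus it is a bordism between cycles representing $\lift{\Sigma_0}$ and
$\lift{\Sigma_1}$.
\end{proof}

\subsection{Proofs of the main theorems.}

\begin{proof}[Proof of Theorem \ref{t:balls}]
Take $(M,\om)$ from \S\ref{ss:data} in case (I), and let $1-\eps<a<1$. We
show that the balls $\chi_k|_{B(a)}$, $k\ge0$, are pairwise non-isotopic.

Suppose that those with indices $k$ and $l$ are isotopic. Since the ball is
simply connected, the isotopy is generated by Hamiltonian functions on its
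images, and these extend to $M$. So there is a Hamiltonian diffeomorphism
$\phi$ of $M$ with $\phi\circ\chi_k=\chi_l$ on $B(a)$. The two charts
$\phi\circ\chi_k$ and $\chi_l$ agree near $B(1-\eps)$. They therefore define
the same blow-up $(W,\Omega)$ of size $1-\eps$ and, taking $a'=a$, the same
blow-down map $b$. Let $\Sigma_0,\Sigma_1\subset W$ be the proper
transforms of their cores $\phi(Q_k)$ and $Q_l$.

By \eqref{eq:line} the lines of the two charts are homologous in $M$, hence
also in the complement of the ball. By Lemma \ref{l:ruled}, both
$\Sigma_0$ and $\Sigma_1$ are $A$-ruled for one and the same class
$A=L-\ell$, with $\Omega(A)=\eps$ and $x(A)=1$. By \eqref{eq:classes} and
\eqref{eq:line} we have $e\cup x=0$ and $e(A)=0$. By \eqref{eq:eps} the
periods of
\[
[\Omega]=h+52F-\eps e-(1-\eps)x
\]
lie in $\eps\ZZ$. Proposition \ref{p:invariance} gives
$\lift{\Sigma_0}=\lift{\Sigma_1}$ in the homology of $b^*P$. Pushing
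forward to $P$, and using that $b$ has degree one on each $\Sigma_i$, we
obtain $\lift{\phi(Q_k)}=\lift{Q_l}$. As $\phi$ is isotopic to the
identity, $\lift{Q_k}=\lift{Q_l}$. Proposition \ref{p:compute} now gives
$(k-l)\hat\zeta=0$, and so $k=l$.
\end{proof}

For the second theorem we blow up two balls. The one at the maximum of $H$
serves as a reference for the position of the other.

\begin{proof}[Proof of Theorem \ref{t:blowups}]
Take $(M,\om)$ in case (II), so that $d=2$ and $c=n-2\ge3$. Put $a=1-\eps$.
Let $M'$ be the blow-up of $M$ along $\chi_\infty|_{B(a)}$. Each $\chi_k$
is also a chart in $M'$. Let $(W_k,\Omega_k)$ be the blow-up of $M'$ along
$\chi_k|_{B(a)}$. All these manifolds are simply connected.

\medskip
\noindent\emph{Claim 1. The manifold $M'$ is K\"ahler and projective.}

On the image of $\chi_\infty$ the K\"ahler structure of $M$ is the toric
product structure of $V$. Use moment coordinates $y$ centred at the centre
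of the ball, and let $\Phi(y)$ be the symplectic potential of this
structure. Choose a smooth convex function $\rho$ on $(0,\infty)$ which
vanishes for $t\ge\eps/2$ and differs from $\frac12t\log t$ by an affine
function near $0$. The function $\Phi(y)+\rho(y_1+\dots+y_n-a)$ differs
from the canonical potential of the polytope \eqref{eq:polytope} by a
smooth function, and has positive definite Hessian on the interior of every
face. It therefore defines a compatible complex structure on the toric
blow-up \cite{Ab}. This structure agrees with the original one outside the
ball of size $1-\eps/2$, so it extends over $M'$. The K\"ahler class is
rational, and Kodaira's theorem finishes the proof of the claim.

\medskip
Let $x_1,x_2\in H^2(W_k)$ be dual to the exceptional divisors coming from
$\chi_k$ and $\chi_\infty$ respectively. Then $h,F,e,x_1,x_2$ is a basis of
$H^2(W_k)$, and
\begin{equation}\label{eq:Wk}
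\begin{aligned}
{}[\Omega_k]&=h+52F-\eps e-(1-\eps)(x_1+x_2),\\
c_1(W_k)&=nh+2F-(c-1)e-(n-1)(x_1+x_2).
\end{aligned}
\end{equation}

\medskip
\noindent\emph{Claim 2. If $\psi:W_k\to W_l$ is a symplectomorphism, then
$\psi^*$ fixes $h,F,e$ and permutes $x_1,x_2$.}

We work with real coefficients, as $H^2$ is torsion free. We have
$F^2=Fe=0$, and $x_j$ annihilates the other four generators. Since $c\ge3$,
the formula for the cohomology of a blow-up shows that $H^4(M)$ is the
direct sum of $H^4(V)$, $H^2(Z)\,e$ and $H^0(Z)\,e^2$. Hence
$h^2,hF,he,e^2,x_1^2,x_2^2$ are linearly independent in $H^4(W_k)$. For
$y=\alpha h+\beta F+\gamma e+\delta_1x_1+\delta_2x_2$ we find
\[
yh=\alpha h^2+\beta hF+\gamma he,\quad yF=\alpha hF,\quad
ye=\alpha he+\gamma e^2,\quad yx_j=\delta_jx_j^2 .
\]
Suppose that multiplication by $y$, as a map $H^2\to H^4$, has rank one.
Comparing $yh$ with $yF$ gives $\alpha=0$. Comparing $yh$ with $ye$ then
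gives $\gamma=0$, and now exactly one of $\beta,\delta_1,\delta_2$ is
non-zero. So the classes of rank one are the non-zero multiples of $F$,
$x_1$ and $x_2$. Of these three primitive classes only $F$ has square zero.
Thus $\psi^*F=\pm F$, and $\psi^*$ permutes $x_1,x_2$ up to signs.

Consequently $\psi^*$ preserves the common annihilator of $x_1$ and $x_2$
in $H^2$, which is spanned by $h,F,e$. Since $\psi^*$ preserves the
symplectic class, \eqref{eq:Wk} shows that the signs on the $x_j$ are
positive. The sign on $F$ is positive because
$\int F\,[\Omega_k]^{n-1}=1$. By \eqref{eq:Wk} again, $\psi^*$ fixes
$h-\eps e$ and $nh-(c-1)e$. These classes are independent, as
$n\eps<1<c-1$. This proves the claim.

\medskip
Let $b_k:W_k\to M$ blow down both balls, and let $P_k=b_k^*P$. Let
$\Sigma_{k,1},\Sigma_{k,2}\subset W_k$ be the proper transforms of $Q_k$
and $Q_\infty$. The two blow-ups may be performed in either order, so by
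Lemma \ref{l:ruled} the hypersurface $\Sigma_{k,j}$ is $A_j$-ruled. Here
$A_j\in H_2(W_k)\cong\ZZ^5$ is the class determined by
\[
h(A_j)=x_j(A_j)=1,\qquad F(A_j)=e(A_j)=x_{3-j}(A_j)=0 .
\]
Define
\[
\kappa_k=h\cap\big(\lift{\Sigma_{k,1}}-\lift{\Sigma_{k,2}}\big)
\in H_{2c}(P_k).
\]
For an element $\kappa$ of a finitely generated abelian group $\Gamma$, let
$\operatorname{div}\kappa\ge0$ be the generator of the subgroup
$\{f(\kappa):f\in\operatorname{Hom}(\Gamma,\ZZ)\}$ of $\ZZ$. It is positive
when $\kappa$ has infinite order, and it is preserved by split injections.

\medskip
\noindent\emph{Claim 3. If $W_k$ and $W_l$ are symplectomorphic, then
$\operatorname{div}\kappa_k=\operatorname{div}\kappa_l$.}

Let $\psi$ be a symplectomorphism. By Claim 2 it preserves $e$, so it is
covered by a bundle isomorphism $\hat\psi:P_k\to P_l$. By the same claim
$\psi_*A_j=A_{\sigma(j)}$ for a permutation $\sigma$ of $\{1,2\}$. Hence
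$\psi(\Sigma_{k,j})$ and $\Sigma_{l,\sigma(j)}$ are both
$A_{\sigma(j)}$-ruled. The periods of $\Omega_l$ lie in $\eps\ZZ$ and
$\Omega_l(A_{\sigma(j)})=\eps$, so Proposition \ref{p:invariance} applies
with $x=x_{\sigma(j)}$. It gives
$\hat\psi_*\lift{\Sigma_{k,j}}=\lift{\Sigma_{l,\sigma(j)}}$. Since
$\psi^*h=h$, we conclude that $\hat\psi_*\kappa_k=\pm\kappa_l$.

\medskip
\noindent\emph{Claim 4. We have
$\operatorname{div}\kappa_k=k\operatorname{div}\hat\zeta$.}

Let $P^\circ\subset P$ be the part lying over the complement of the two
balls outside which $b_k$ is the identity. By excision $H_i(P,P^\circ)=0$
for $i<2n$. As $2c=2n-4$, the inclusion induces an isomorphism
$H_{2c}(P^\circ)\to H_{2c}(P)$. It factors as
\[
H_{2c}(P^\circ)\to H_{2c}(P_k)\to H_{2c}(P),
\]
so the first arrow is a split injection. The class
$h\cap\lift{\Sigma_{k,j}}$ is represented by the section $s$ over the
hyperplane $\Pi\times\{0\}$ of the corresponding chart. This hyperplane
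misses both balls, so $\kappa_k$ comes from $H_{2c}(P^\circ)$. Its image in
$H_{2c}(P)$ is
\[
h\cap\big(\lift{Q_k}-\lift{Q_\infty}\big)=k\hat\zeta
\]
by Proposition \ref{p:compute}. The claim follows.

\medskip
Since $\hat\zeta$ has infinite order, $\operatorname{div}\hat\zeta>0$.
Claims 3 and 4 show that $W_k$ and $W_l$ are symplectomorphic only if
$k=l$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} M. Abreu, \emph{K\"ahler geometry of toric manifolds in
symplectic coordinates}, Fields Inst. Commun. 35 (2003), 1--24.

\bibitem{Bi} P. Biran, \emph{Connectedness of spaces of symplectic
embeddings}, Int. Math. Res. Not. (1996), 487--491.

\bibitem{De} T. Delzant, \emph{Hamiltoniens p\'eriodiques et images
convexes de l'application moment}, Bull. Soc. Math. France 116 (1988),
315--339.

\bibitem{EG} Y. Eliashberg and M. Gromov, \emph{Convex symplectic
manifolds}, Proc. Sympos. Pure Math. 52, Part 2 (1991), 135--162.

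\bibitem{EV} M. Entov and M. Verbitsky, \emph{K\"ahler-type embeddings of
balls into symplectic manifolds}, J. Assoc. Math. Res. 1 (2023).

\bibitem{Go} E. Gonz\'alez, \emph{Classifying semi-free Hamiltonian
$S^1$-manifolds}, Int. Math. Res. Not. (2011), 387--418.

\bibitem{GS} V. Guillemin and S. Sternberg, \emph{Birational equivalence in
the symplectic category}, Invent. Math. 97 (1989), 485--522.

\bibitem{HM} G. Horrocks and D. Mumford, \emph{A rank 2 vector bundle on
$\mathbb P^4$ with 15,000 symmetries}, Topology 12 (1973), 63--81.

\bibitem{KW} L. Kessler and N. Wardenski, \emph{On isomorphisms of
semi-free Hamiltonian $S^1$-manifolds and fixed point data},
arXiv:2505.14000.

\bibitem{La} F. Lalonde, \emph{Isotopy of symplectic balls, Gromov's radius
and the structure of ruled symplectic 4-manifolds}, Math. Ann. 300 (1994),
273--296.

\bibitem{LM} F. Lalonde and D. McDuff, \emph{The geometry of symplectic
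energy}, Ann. of Math. 141 (1995), 349--371.

\bibitem{Mc87} D. McDuff, \emph{Examples of symplectic structures}, Invent.
Math. 89 (1987), 13--36.

\bibitem{Mc91} D. McDuff, \emph{Blow ups and symplectic embeddings in
dimension 4}, Topology 30 (1991), 409--421.

\bibitem{Mc93} D. McDuff, \emph{Remarks on the uniqueness of symplectic
blowing up}, in: Symplectic Geometry, London Math. Soc. Lecture Note Ser.
192, 1993.

\bibitem{Mc98} D. McDuff, \emph{From symplectic deformation to isotopy},
in: Topics in Symplectic 4-Manifolds, International Press, 1998.

\bibitem{MS1} D. McDuff and D. Salamon, \emph{Introduction to Symplectic
Topology}, 3rd ed., Oxford University Press, 2017.

\bibitem{MS2} D. McDuff and D. Salamon, \emph{$J$-holomorphic Curves and
Symplectic Topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{MT} D. McDuff and L. Traynor, \emph{The 4-dimensional symplectic
camel and related results}, in: Symplectic Geometry, London Math. Soc.
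Lecture Note Ser. 192, 1993.

\bibitem{Sch} F. Schlenk, \emph{Symplectic embedding problems, old and
new}, Bull. Amer. Math. Soc. 55 (2018), 139--182.

\bibitem{SW} I. Smith and A. Ward, \emph{Mapping-space Gromov--Witten
classes and the Fano variety of lines}, arXiv:2611.05324.

\bibitem{Vo} C. Voisin, \emph{Hodge Theory and Complex Algebraic Geometry
I}, Cambridge University Press, 2002.

\end{thebibliography}
\end{document}
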